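\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\bA}{\mathbb A}
\newcommand{\bC}{\mathbb C}
\newcommand{\bF}{\mathbb F}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\U}{\mathrm U}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Fr}{\mathrm{Fr}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\mult}{mult}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notations}
\newtheorem{remark}[theorem]{Remark}

\title{Weil numbers of large multiplicity in Jacobians over finite fields}
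\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For each nonzero abelian variety $A$ over a finite field, we construct curves of every large genus $g$ over the same field whose Jacobian contains $g^{1-o(1)}$ copies of $A$ up to isogeny. The exponent is optimal. Thus the large ranks found by Tate and Shafarevich for supersingular elliptic curves occur, with the same exponent, for every constant abelian variety, and in particular for every fixed ordinary elliptic curve. The curves come from one-dimensional Newton strata of unitary Shimura varieties of large dimension. The copies of $A$ come from theta lifts, and their Frobenius eigenvalues are prescribed through the choice of a CM-type.
\end{abstract}

\tableofcontents

\section{Introduction}

We determine the exponent with which the multiplicity of a fixed Frobenius eigenvalue can grow with the genus of a curve.

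\begin{theorem}\label{thm_intro}
For every prime number $p$ there is a sequence of curves $C_g$ over $\bF_p$, with $C_g$ of genus $g$, such that every Weil $p$-number is an eigenvalue of Frobenius on $H^1(C_g)$ with multiplicity $g^{1-o(1)}$ as $g\to\infty$.
\end{theorem}

The term $o(1)$ depends on the Weil number. No curve can do much better, since the explicit formula bounds all multiplicities by $O(g/\log g)$; see Lemma \ref{upper}. In terms of abelian varieties, the theorem reads as follows.

\begin{corollary}\label{cor_intro}
Let $A$ be a nonzero abelian variety over a finite field $\bF_q$.
\begin{enumerate}
\item The largest $r$ such that $A^r$ is an isogeny factor of the Jacobian of a curve of genus $g$ over $\bF_q$ is $g^{1-o(1)}$.
\item The largest rank of $A(K)$, for $K$ a function field of genus $g$ with field of constants $\bF_q$, is $g^{1-o(1)}$.
\item The smallest genus of a curve over $\bF_q$ whose Jacobian maps onto $A^r$ is $r^{1+o(1)}$.
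\end{enumerate}
\end{corollary}

The subject begins in 1967 with Tate and Shafarevich \cite{TS67}. They found a fixed supersingular elliptic curve in quotients of Fermat Jacobians, with multiplicity of order $g/\log g$. Brumer \cite{Bru92} proved an upper bound of this shape for ranks of elliptic curves over function fields, and Ulmer \cite{Ulm02} showed that it is also attained by non-isotrivial curves. These examples rest on Gauss sums all of whose slopes are $1/2$. Bouw, Diem and Scholten \cite{BDS04,DS07} found large powers of \emph{ordinary} elliptic curves in hyperelliptic Jacobians over $\overline\bF_p$, but there the elliptic curve and its field of definition are allowed to vary with the power.

For a fixed but arbitrary $A$, the multiplicity is known to be unbounded. This follows from the Bertini theorems over finite fields of Gabber \cite{Gab01} and Poonen \cite{Poo04}, which answered questions of Katz \cite{Kat99}; Bruce and Li \cite{BL20} made the construction effective. The curves obtained in this way are complete intersections in $A^r$, and their genus grows at least factorially with $r$. As far as we know, it was open whether the multiplicity of a general $A$ can grow like any positive power of $g$, and the exponent was not known for any ordinary elliptic curve. Corollary \ref{cor_intro} settles both questions. We do not decide whether the finer order $g/\log g$ is always attained.

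Our curves lie in the reduction modulo $p$ of a compact Shimura variety for $\U(1,n-1)$. For each even $n\geqslant4$ they give the exponent $1-n/(n^2-1)$. The proof has three ingredients.
\begin{itemize}
\item A Weil number is determined up to a root of unity by its slopes. Following Honda \cite{Hon68}, we can therefore obtain it as a value of a Hecke character $\mu$, by choosing a CM-type.
\item The theta correspondence from $\U(n-1)$ to $\U(n)$ attached to $\mu$ produces a large part of the middle cohomology. If the form being lifted is Steinberg at a place above $p$, its Frobenius eigenvalues form a geometric progression, which is controlled by the central character. The smallest eigenvalue of the lift is then, up to a root of unity, a value of $\mu$ times $p^{1/2}$, whatever the form.
\item This eigenvalue has weight one. The geometry of Harris--Taylor \cite{HT01} and Taylor--Yoshida \cite{TY07} forces it to occur in the Newton stratum of dimension one. That stratum is smooth and has a bounded number of components.
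\end{itemize}

For $n=2$ the corresponding phenomenon is classical: CM elliptic curves occur in modular Jacobians \cite{Shi71}. Theta lifts were counted in congruence towers by Cossutta and Marshall \cite{CM13} in order to study Betti numbers. Curves inside moduli spaces of Drinfeld modules of higher rank were used in \cite{BBGS15} to obtain many rational points. Our proof does not use the endoscopic classification for unitary groups.

\subsection{Organization of the paper}
Section \ref{prelim} states the results on Shimura varieties and automorphic forms that we quote. In Section \ref{sec_main} we state the main result, Theorem \ref{main}, and derive the statements above. Section \ref{sec_weil} constructs the CM-field and the CM-types, and Section \ref{sec_strata} constructs the curves. We count theta lifts in Section \ref{sec_count} and find their eigenvalues of weight one in Section \ref{sec_galois}. Section \ref{sec_proof} removes the roots of unity, descends the curves to $\bF_p$ and completes the proof.

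\subsection{Conventions}
\begin{enumerate}
\item A curve is smooth, projective and geometrically connected. We regard $\overline\bQ$ as a subfield of $\bC$. A Weil $q$-number is an algebraic integer all of whose conjugates have absolute value $q^{1/2}$.
\item We fix primes $p\neq\ell$ and identify $\overline\bQ_\ell$ with $\bC$. Cohomology is geometric \'etale cohomology with coefficients in $\overline\bQ_\ell$. Multiplicities of eigenvalues are algebraic multiplicities.
\item Frobenius elements are geometric and correspond to uniformizers. The representation $\bQ_\ell(-1)$ has Hodge--Tate weight $1$.
\item We write $\times$ for normalized parabolic induction, $\St$ for the Steinberg representation, and $\mult(\pi)$ for the multiplicity of $\pi$ in the space of automorphic forms. The infinitesimal character of the trivial representation is called trivial. If $L$ is a compact open subgroup, $e_L$ is its characteristic function divided by its volume.
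\end{enumerate}

\section{Preliminaries}\label{prelim}

\begin{notation}\label{setup}
Let $F$ be a CM-field with maximal totally real subfield $F^+\neq\bQ$. We assume that $F$ contains an imaginary quadratic field $E$ in which $p$ splits, and that $F$ has a place $w$ with residue field $\bF_p$. Let $\varpi$ be a uniformizer at $w$, and $\varphi\in\Gal(\overline F_w/F_w)$ a lift of Frobenius. Let $\bA$ be the ring of ad\`eles of $F^+$. We fix an even integer $n\geqslant4$ and put $m=n-1$.

A finite place of $F^+$ is \emph{split} if it splits in $F$. It is \emph{$E$-split} if it lies over a prime number that splits in $E$; it is then split. A place $y$ of $F$ above a split place identifies the local unitary groups with general linear groups over $F_y$. We use the same letter for $y$ and for the place below it.
\end{notation}

\subsection{Shimura varieties}
Fix an embedding $\tau_0:F\to\bC$. Let $V$ be a hermitian space over $F$ of signature $(1,n-1)$ at $\tau_0$ and $(0,n)$ at the other real places of $F^+$. Put $G=\U(V)$ and $T=\U(1)$. For a neat compact open subgroup $K\subset G(\bA_f)$, let $S_K$ be the associated Shimura variety \cite[\S3]{RSZ20}. It is smooth and projective of dimension $m$ over $F$. By \cite[\S2]{Del71}, its geometric components form a principal homogeneous space under the finite group
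\[\Delta_K=T(F^+)\backslash T(\bA_f)/\det K,\]
on which Hecke operators act through the determinant.

Let $Z$ be the $\bQ$-torus of elements $z\in F^\times$ with $z\bar z\in\bQ^\times$. It carries the Shimura datum given by the CM-type that is induced from $E$ and contains $\tau_0$. The product of $S_K$ with a finite Shimura variety for $Z$ is of PEL type, with reflex field $F$ \cite[\S3]{RSZ20}. Results on PEL varieties apply to $S_K$ through this product.

For an irreducible representation $\pi_f$ of $G(\bA_f)$, put
\[M(\pi_f)=\Hom_{G(\bA_f)}\Big(\pi_f,\varinjlim_K H^m(S_K)\Big).\]
This is a finite-dimensional representation of $\Gal(\overline F/F)$, and $H^m(S_K)=\bigoplus_{\pi_f}\pi_f^K\otimes M(\pi_f)$.

\begin{theorem}\label{cohomology}
\begin{enumerate}
\item For $0\leqslant a\leqslant m$ there is a discrete series representation $\pi_\infty^a$ of $G(F^+\otimes\bR)$, with trivial infinitesimal character, with the following property. For every $\pi_f$, the representation $M(\pi_f)$ is Hodge--Tate above $\ell$, and the weight $a$ occurs at $\tau_0$ with multiplicity at least $\mult(\pi_\infty^a\otimes\pi_f)$.
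\item For almost all prime numbers $\ell'$ totally split in $F$ and all places $y\mid\ell'$ of $F$, the Frobenius at $y$ acting on $M(\pi_f)$ is annihilated by $\det(X-\ell'^{\,m/2}s_y)$. Here $s_y\in\GL_n(\bC)$ is the Satake parameter of $\pi_y$.
\end{enumerate}
\end{theorem}
The first statement is Matsushima's formula \cite[VI.4, VII]{BW00} combined with the Hodge--Tate comparison theorem. The second is the congruence relation; see \cite{Wed00}, or \cite[Theorem III]{DHKZ24} for Shimura varieties of Hodge type.

\begin{remark}
With some sign conventions, all the $s_y$ are replaced by their inverses. Replacing $V$ by the conjugate hermitian space does not change $G$, and it changes the identifications with $\GL_n(F_y)$ by the inverse transpose. We make the choice for which the relation holds as stated.
\end{remark}

Let $K_p=\prod_y\GL_n(\cO_y)$, the product being over the places of $F^+$ above $p$. Let $I_p\subset K_p$ be obtained by replacing the factor at $w$ by an Iwahori subgroup. For $K=K^pK_p$ with $K^p$ neat, write $K(w)=K^pI_p$.

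\begin{theorem}\label{models}
The varieties $S_K$ have smooth projective models $\cS_K$ over $\cO_w$. The transition maps and the action of $G(\bA_f^p)$ extend to finite \'etale morphisms of these models. Moreover:
\begin{enumerate}
\item After an unramified extension of $\cO_w$, the scheme $\cS_K$ carries an abelian scheme $B$ with an action of $\cO_F$, whose Hodge line bundle $\det\omega_B$ is ample. The group $\cG=B[w^\infty]$ is a Barsotti--Tate $\cO_w$-module of dimension $1$ and height $n$, and it is the universal deformation at every closed point of the geometric special fibre. The group $B[\bar w^\infty]$ is dual to $\cG$, and the other factors of $B[p^\infty]$ are \'etale or multiplicative.
\item The chains $\cG=\cG_0\to\dots\to\cG_n=\cG/\cG[w]$ of $\cO_w$-isogenies of degree $p$ define a strictly semistable model of $S_{K(w)}$, finite over $\cS_K$. Its special fibre is a union of smooth divisors $Y_1,\dots,Y_n$, where $Y_i$ is the locus on which the $i$-th isogeny has connected kernel.
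\end{enumerate}
\end{theorem}
The smooth PEL model is constructed in \cite[\S4]{RSZ20}; we take a neat level away from $p$ on $Z$ as well. Projectivity and ampleness are in \cite[\S\S5.3.3, 7.2.4]{Lan13}. Since $Z(\bQ)$ is dense in $Z(\bQ_p)$, the prime-to-$p$ Hecke operators of $Z$ act on the finite factor through a simply transitive finite group, and $\cS_K$ is the quotient of the PEL model by this group. These operators preserve $\cG$. Hence the scheme of chains descends to $\cO_w$, and the loci defined by the height of $\cG$ descend to $\bF_p$. The second statement is \cite[Proposition 3.4]{TY07}, a local computation on the deformation space of $\cG$.

\subsection{Galois representations}
Let $W$ be a skew-hermitian space of dimension $m$ over $F$, definite at some real place, and let $H=\U(W)$. The quotient $H(F^+)\backslash H(\bA)$ is compact.

\begin{theorem}\label{galois}
Let $\sigma$ be an automorphic representation of $H$. Assume that $\sigma_\infty$ is a discrete series representation with trivial infinitesimal character, and that $\sigma_w=\St\otimes(\xi\circ\det)$ with $\xi$ unramified.
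\begin{enumerate}
\item There is a conjugate self-dual cuspidal representation $\Pi$ of $\GL_m(\bA_F)$, with trivial infinitesimal character, which is the base change of $\sigma$ at almost all places and at all $E$-split places. Its finite components are tempered.
\item There is a semisimple representation $\rho_\sigma$ of $\Gal(\overline F/F)$ with Hodge--Tate weights $0,\dots,m-1$ at every embedding. At each finite place $y\nmid\ell$, its Frobenius-semisimplified Weil--Deligne representation, monodromy included, corresponds to $\Pi_y\otimes|\det|^{(1-m)/2}$.
\end{enumerate}
\end{theorem}
\begin{proof}
As $m$ is odd, a similitude $g$ of $W$ with rational factor $\nu$ is the product of $\nu^{(1-m)/2}\det g\in Z$ and an element of $H$. Extend the central character of $\sigma$ to an automorphic character of $Z$ that is trivial at infinity. This extends $\sigma$ to a cohomological automorphic representation of the similitude group. By \cite[Theorem A.1]{Shi14}, it has a base change $\Pi$ with the stated compatibilities, which is an isobaric sum of discrete representations. Since $\Pi_w$ is square-integrable, $\Pi$ is cuspidal. The remaining statements are \cite[Theorem VII.1.9, Corollary VII.1.11]{HT01} and \cite[Theorem 1.2]{TY07}.
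\end{proof}

\subsection{Theta correspondence}
\begin{definition}
Let $\Phi$ be a CM-type of $F$. A \emph{character of type $\Phi$} is a unitary Hecke character $\mu$ of $F$ which is unramified above $p$, restricts on $\bA^\times$ to the quadratic character of $F/F^+$, and is given by $z\mapsto z/|z|$ at each $\tau\in\Phi$. We put
\[\beta(\mu)=p^{1/2}\mu_w(\varpi)^{-1}.\]
\end{definition}
Such characters exist. Let $U$ be a compact open group of finite id\`eles of $F$, maximal above $p$ and sufficiently small elsewhere. If $x\in F^\times$ lies in $F_\infty^\times\bA^\times U$, then $x/\bar x$ is a root of unity that is close to $1$ at some place, so $x\in F^+$. The prescriptions therefore define a character of $F^\times F_\infty^\times\bA^\times U$ that is trivial on $F^\times U$, and any extension of it will do.

Fix a nontrivial character $\psi$ of $\bA/F^+$. Let $\omega$ be the Weil representation of $H\times G$ attached to $\psi$ and to the splitting characters $\chi_V=\mu^n$ and $\chi_W=\mu^m$, normalized as in \cite{GI16}. By Howe duality \cite{How89,Min08,GT16}, the local lift $\theta(\sigma_y)$ of an irreducible representation is zero or irreducible. When it is nonzero, it determines $\sigma_y$.

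\begin{theorem}\label{local_theta}
\begin{enumerate}
\item If $y$ is split and $\sigma_y$ is unitary, then $\theta(\sigma_y)=(\sigma_y\otimes\mu_y^{-1}\circ\det)\times\mu_y^m$.
\item Let $y\nmid2$ be an inert place where $\mu$ and $\psi$ are unramified and where $V$ and $W$ are given self-dual lattices. If $\sigma_y$ is unramified, then $\theta(\sigma_y)$ is nonzero and unramified.
\item Let $y$ be a real place and $\pi_y$ a discrete series representation of $\U(V_y)$ with trivial infinitesimal character. There is a skew-hermitian space $W_y$ of dimension $m$, definite if $V_y$ is, and a discrete series representation $\sigma_y$ of $\U(W_y)$ with trivial infinitesimal character, such that $\theta(\sigma_y)=\pi_y$.
\end{enumerate}
\end{theorem}
For the first two statements see \cite{Min08} and \cite[Chapitre 5]{MVW87}. The third is due to Li \cite{Li90}, and is recalled in our normalization in \cite[Remarks 4.2 and 4.5]{Ich20}. Explicitly, the Harish-Chandra parameter of $\sigma_y$ is obtained from that of $\pi_y$ by deleting the entry $m/2$ and adding $1/2$ to the others. After subtracting $n/2$, its entries are $-1,\dots,-m$, so Li's regularity condition holds.

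\begin{proposition}\label{global_theta}
Let $\sigma$ be as in Theorem \ref{galois}, and assume that all its local lifts are nonzero. Then $\theta(\sigma)=\bigotimes_y\theta(\sigma_y)$ satisfies $\mult(\theta(\sigma))\geqslant\mult(\sigma)$.
\end{proposition}
\begin{proof}
The space $V$ is anisotropic, $\dim V=\dim W+1$, and the local lifts are nonzero. In this situation \cite[Theorems 1.2(ii) and 1.3(ii)]{GQT14} say that the standard $L$-function of $\sigma$, twisted by the splitting character, is holomorphic at $s=1$. They also say that if its value is nonzero, then every automorphic realization of $\sigma$ has a nonzero global lift.

Outside a finite set of places, this $L$-function is that of a unitary twist of $\Pi$, which does not vanish at $s=1$ by \cite{JS76}. The remaining local factors have no zeros. So the global lifts are nonzero. The space of automorphic forms on $G$ is semisimple, so each lift factors through $\theta(\sigma)$ by Howe duality. We obtain an injective conjugate-linear map from the multiplicity space of $\sigma$ to that of $\theta(\sigma)$.
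\end{proof}

\section{Main result and consequences}\label{sec_main}

\begin{theorem}\label{main}
Let $\alpha_1,\dots,\alpha_s$ be Weil $p$-numbers and let $n\geqslant4$ be even. There are an integer $N\geqslant2$, constants $c,c'>0$, and a tower of finite \'etale covers $\dots\to D_2\to D_1$ of curves over $\bF_p$, such that for all large $k$:
\begin{itemize}
\item the genus of $D_k$ is at most $c'N^{k(n^2-1)}$;
\item each $\alpha_i$ is an eigenvalue of Frobenius on $H^1(D_k)$ with multiplicity at least $cN^{k(n^2-n-1)}$.
\end{itemize}
\end{theorem}

The proof occupies Sections \ref{sec_weil} to \ref{sec_proof}. To deduce the results of the introduction we need two known facts, whose short proofs we include. The use of double covers to reach every genus comes from \cite{EHK04}.

\begin{lemma}\label{upper}
On a curve $C$ of genus $g\geqslant2$ over $\bF_q$, every Frobenius eigenvalue has multiplicity $O_q(g/\log g)$.
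\end{lemma}
\begin{proof}
Write the eigenvalues as $q^{1/2}e^{i\theta_j}$. The real numbers $t_k=\sum_je^{ik\theta_j}$ satisfy $t_k\leqslant2q^{k/2}$, because $\#C(\bF_{q^k})\geqslant0$. The Fej\'er kernel $f(x)=1+2\sum_{0<k<b}(1-k/b)\cos kx$ is nonnegative, and $f(0)=b$. If the angle $\theta$ occurs $r$ times, then
\[rb\leqslant\sum_j\big(f(\theta_j-\theta)+f(\theta_j)\big)=4g+2\sum_{0<k<b}\Big(1-\frac kb\Big)(1+\cos k\theta)\,t_k\leqslant4g+O(q^{b/2}).\]
Take $b=\lceil2\log_qg\rceil$.
\end{proof}

\begin{lemma}\label{double}
A curve $D$ of genus $h\geqslant1$ over $\bF_p$ has a separable double cover of genus $g$ for every $g\geqslant10h$.
\end{lemma}
\begin{proof}
Put $d=g-2h+1>8h$. By the Weil bounds, $D$ has at least $(p^d-(2+7h)p^{d/2})/d$ closed points of degree $d$, and this number is positive. If $p$ is odd, it exceeds $(1+\sqrt p)^{2h}$, hence the class number. There is then a function $f$ with divisor $P-P'$, where $P\neq P'$ have degree $d$, and we take $y^2=f$. If $p=2$, Riemann--Roch gives a function $f$ whose only pole is a simple pole at a point of degree $d$, and we take $y^2-y=f$. In both cases the different has degree $2d$, so the cover has genus $2h-1+d=g$.
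\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_intro}]
Apply Theorem \ref{main}. For large $g$, let $k$ be maximal with $10c'N^{k(n^2-1)}\leqslant g$. By Lemma \ref{double}, some curve of genus $g$ covers $D_k$. On this curve each $\alpha_i$ has multiplicity at least a constant times $g^{1-n/(n^2-1)}$.

Now enumerate the Weil $p$-numbers. As $n$ is arbitrary, for every $s$ there is $g_s$ with the following property: in each genus $g\geqslant g_s$, some curve has the first $s$ of them with multiplicity at least $g^{1-1/s}$. We may assume that $g_s$ is strictly increasing, and we take such a curve as $C_g$ for $g_s\leqslant g<g_{s+1}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_intro}]
Let $q=p^f$. The $f$-th roots of the Frobenius eigenvalues of $A$ are Weil $p$-numbers. So the characteristic polynomial of $A^r$ divides that of the Jacobian of $C_g\otimes\bF_q$ for some $r=g^{1-o(1)}$. By Tate's theorem \cite{Tat66}, $A^r$ is then an isogeny factor of this Jacobian. By the same theorem, for a curve $C$ with Jacobian $J$, the rank of $A(\bF_q(C))$, which is that of $\Hom(J,A)$, is the number of pairs of equal eigenvalues of $J$ and $A$. Together with Lemma \ref{upper}, this gives all three statements.
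\end{proof}

\section{A realization result about Weil numbers}\label{sec_weil}

The next proposition is a form of Honda's construction \cite{Hon68,Tat71}. We need one field for several Weil numbers, and we need the residue field of $w$ to be $\bF_p$. The slopes are imposed by distributing a CM-type on a compositum with a totally real field, as in \cite[\S5]{Agu24}. Here we take that field totally ramified at $p$.

\begin{proposition}\label{realization}
Let $\alpha_1,\dots,\alpha_s$ be Weil $p$-numbers. There are $F$ and $w$ as in Notations \ref{setup}, and CM-types $\Phi_1,\dots,\Phi_s$ of $F$, such that $\beta(\mu_i)/\alpha_i$ is a root of unity for every character $\mu_i$ of type $\Phi_i$.
\end{proposition}
\begin{proof}
Valuations of $\overline\bQ$ above $p$ are normalized by $\nu(p)=1$; fix one of them, $\nu_0$. Choose an imaginary quadratic field $E$ in which $p$ splits, and a Galois CM-field $L$ containing $E$ and the $\alpha_i$. Let $F_0\subset L$ be the decomposition field of $\nu_0$. It contains $E$, so it is a CM-field. Its completion at the place $w_0$ induced by $\nu_0$ is $\bQ_p$.

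For each valuation $\nu$ above $p$, there is thus exactly one embedding $\tau_\nu:F_0\to\overline\bQ$ such that $\nu\circ\tau_\nu$ defines $w_0$. Namely, if $\nu|_L=\nu_0\circ\gamma^{-1}$ with $\gamma\in\Gal(L/\bQ)$, then $\tau_\nu=\gamma|_{F_0}$. So $\nu|_L\mapsto\tau_\nu$ is a bijection onto $\Hom(F_0,\bC)$, and we may define
\[s_i(\tau_\nu)=\nu(\alpha_i)\in[0,1].\]
Since $\alpha_i\bar\alpha_i=p$, we have $s_i(\tau)+s_i(\bar\tau)=1$.

Choose $e\geqslant2$ such that all the numbers $es_i(\tau)$ are integers. By weak approximation there is a rational polynomial of degree $e$ which is Eisenstein at $p$ and has only real roots. Let $R$ be the field that it defines, and put $F=F_0\otimes_\bQ R$. The polynomial remains Eisenstein at $w_0$. Hence $F$ is a CM-field with a unique place $w$ above $w_0$, and this place has ramification index $e$ and residue field $\bF_p$.

Each embedding of $F_0$ has $e$ extensions to $F$. For each pair $\{\tau,\bar\tau\}$, put in $\Phi_i$ exactly $es_i(\tau)$ extensions of $\tau$, together with the conjugates of its other extensions. This defines a CM-type which has $es_i(\tau)$ elements above every $\tau$.

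Let $x$ generate a power $w^h$ of the prime $w$, with $h\geqslant1$. We have $\prod_{\tau\in\Phi_i}|\tau(x)|=p^{h/2}$, and $\mu_i$ has finite order on local units. The equality $\mu_i(x)=1$ therefore gives
\[\beta(\mu_i)^h=\zeta\prod_{\tau\in\Phi_i}\tau(x)\]
for a root of unity $\zeta$. In particular $\beta(\mu_i)$ is a Weil $p$-number. The valuation $\nu(\tau(x))$ equals $h/e$ if $\tau$ extends $\tau_\nu$, and $0$ otherwise. Hence $\nu(\beta(\mu_i))=s_i(\tau_\nu)=\nu(\alpha_i)$ for all $\nu$. So $\beta(\mu_i)/\alpha_i$ is a unit whose conjugates all have absolute value $1$, and Kronecker's theorem applies.
\end{proof}

\section{The Newton stratum of dimension one}\label{sec_strata}

Let $K=K^pK_p$ be as in Theorem \ref{models}. For $1\leqslant h\leqslant n$, let $X^{[h]}$ be the reduced closed subscheme of the special fibre of $\cS_K$ on which the connected part of $\cG$ has height at least $h$. We put $X_K=X^{[n-1]}$. Its formation commutes with the \'etale transition maps and with Hecke operators prime to $p$.

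\begin{proposition}\label{connected}
The scheme $X_K$ is smooth and projective of pure dimension $1$ over $\bF_p$. Its geometric components are in Hecke-equivariant bijection with those of $S_K$.
\end{proposition}
\begin{proof}
We work over $\overline\bF_p$. The scheme $X^{[1]}$ is the whole special fibre. As $\cS_K$ is smooth and proper, its components correspond to those of $S_K$.

On $X^{[h]}$, multiplication by $\varpi$ in the formal module of $\cG$ has the form $a_hx^{p^h}+\cdots$, and $a_h$ is a section of $\omega_\cG^{\otimes(p^h-1)}$. Since $\cG$ is everywhere the universal deformation, $X^{[h]}$ is smooth of pure dimension $n-h$, and $X^{[h+1]}$ is the divisor of $a_h$; see \cite[Lemma II.1.1, Corollary III.4.4]{HT01}. An ample effective divisor on a smooth connected projective variety of dimension at least $2$ is nonempty and connected. By induction on $h$, it is therefore enough to prove that $\omega_\cG$ is ample.

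Let $\mathcal H$ be a $p$-divisible group over a curve over $\overline\bF_p$. The Hodge filtration shows that its Dieudonn\'e bundle has degree $\deg\omega_{\mathcal H}-\deg\omega_{\mathcal H^\vee}$. The conjugate filtration shows that the same degree is $p$ times this number. Hence $\deg\omega_{\mathcal H}=\deg\omega_{\mathcal H^\vee}$, and both vanish if $\mathcal H$ is \'etale. Applying this to the factors of $B[p^\infty]$, we see that the ample bundle $\det\omega_B$ is numerically equivalent to $\omega_\cG^{\otimes2}$. So $\omega_\cG$ is ample.
\end{proof}

Let $\Fr$ denote the Frobenius endomorphism of $X_K\otimes\overline\bF_p$.

\begin{proposition}\label{weight_one}
Let $g\in G(\bA_f^p)$ normalize $K^p$, and assume that a positive power of $g$ is central. Let $x\in\bC$ have absolute value $p^{1/2}$. The multiplicity of $x$ as an eigenvalue of $g\varphi$ on $H^m(S_{K(w)})$ is at most $n$ times its multiplicity as an eigenvalue of $g\circ\Fr$ on $H^1(X_K)$.
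\end{proposition}
\begin{proof}
The centre acts through a finite group, so $g$ acts with finite order. For $I\subset\{1,\dots,n\}$ put $Y_I=\bigcap_{i\in I}Y_i$. The weight spectral sequence of \cite{RZ82} is
\[E_1^{a,b}=\bigoplus_{j\geqslant\max(0,-a)}\ \bigoplus_{|I|=a+2j+1}H^{b-2j}(Y_I)(-j)\ \Longrightarrow\ H^{a+b}(S_{K(w)}).\]
It is equivariant for $g$ and $\varphi$ \cite[Proposition 3.5]{TY07}. The eigenvalues of $g\varphi$ on $E_1^{a,b}$ have absolute value $p^{b/2}$. So in degree $m$ the eigenvalue $x$ can only come from
\[E_1^{m-1,1}=\bigoplus_{|I|=n-1}H^1(Y_I).\]

We claim that each of these $n$ schemes $Y_I$ maps bijectively onto $X_K$ on geometric points. A chain with $n-1$ connected steps lies over a point of $X_K$. At such a point, the connected part of $\cG[w]$ has exactly one subgroup of each possible order, since $\cG$ has dimension $1$. If the connected part has height $n$, there is a single chain, and it lies on every $Y_i$. If it has height $n-1$, the \'etale part has order $p$, and there is exactly one chain for each position of the \'etale step. This proves the claim.

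The finite map $Y_I\to X_K$ is thus a universal homeomorphism. It gives an isomorphism $H^1(X_K)\cong H^1(Y_I)$ which commutes with $g$ and with Frobenius.
\end{proof}

\section{Counting theta lifts}\label{sec_count}

For a split place $v$ and $k\geqslant1$, put
\[K_{v,k}=\cO_v^\times\cdot\ker\big(\GL_n(\cO_v)\to\GL_n(\cO_v/v^k)\big),\]
and define $L_{v,k}\subset\GL_m(\cO_v)$ in the same way. Let $N$ be the cardinality of the residue field of $v$. Then $[K_{v,1}:K_{v,k}]=N^{(k-1)(n^2-1)}$ and $[L_{v,1}:L_{v,k}]=N^{(k-1)(m^2-1)}$.

\begin{proposition}\label{count}
Let $\mu$ be a character of type $\Phi$ and let $0\leqslant a\leqslant m$. There is a space $W$ such that, for almost every $E$-split place $v$, one can find a compact open subgroup $K^{p,v}\subset G(\bA_f^{p,v})$, an integer $r_0\geqslant1$, a constant $c>0$ and a set $\cP$ of automorphic representations of $G$ with the following properties.
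\begin{enumerate}
\item Each $\pi\in\cP$ equals $\theta(\sigma)$ for some $\sigma$ as in Theorem \ref{galois} with $\xi(\varpi)^{r_0}=1$. The central character of $\pi$ has order dividing $r_0$.
\item Each $\pi\in\cP$ has $\pi_\infty=\pi_\infty^a$, and has a nonzero vector fixed by $K^{p,v}I_p$.
\item For all large $k$,
\[\sum_{\pi\in\cP}\mult(\pi)\dim\pi_v^{K_{v,k}}\geqslant cN^{k(n^2-n-1)}.\]
\end{enumerate}
\end{proposition}

We first treat the nonsplit places at which some of the data ramify.

\begin{lemma}\label{supercuspidal}
Let $y$ be a finite nonsplit place. For any $W$, there is a supercuspidal representation $\sigma_y$ of $H_y=\U(W_y)$ with $\theta(\sigma_y)\neq0$.
\end{lemma}
\begin{proof}
Let $\mathbb W=V_y\otimes W_y$ be the symplectic space, and let $\varrho(x)$, for $x\in\mathbb W$, be the operators of the Heisenberg representation. Identify the Lie algebra $\mathfrak h$ of $H_y$ with its dual by the trace form $b$. For small $X\in\mathfrak h$ put $g_X=(X-1)(X+1)^{-1}$, so that $g_0=-1$. The formula of \cite[Chapitre 2, II.2]{MVW87} for the Weil representation becomes, after the change of variable $x\mapsto(1-g_X)x$,
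\begin{equation}\label{eq_weil}
(\omega(g_X)\phi,\phi')=c(X)\int_{\mathbb W}\psi\big(b(J(x),X)\big)\,(\varrho(x)\phi,\phi')\,dx.
\end{equation}
Here $c(X)\neq0$, and $J:\mathbb W\to\mathfrak h$ is the moment map, for which $b(J(x),X)$ is a fixed nonzero multiple of $\langle x,Xx\rangle$. The functions $x\mapsto(\varrho(x)\phi,\phi')$ span $C_c^\infty(\mathbb W)$. The left side of \eqref{eq_weil} and the integral are both locally constant in $X$, so $c(X)$ is constant near $0$.

A basis of $W_y$ identifies $\mathbb W$ with $V_y^m$. It also identifies $\mathfrak h$ with the hermitian matrices, preserving invertibility, in such a way that $J$ becomes the Gram matrix. Hermitian spaces over $F_y$ are classified by dimension and discriminant, so every nondegenerate one of dimension $m$ embeds in $V_y$. Hence the image of $J$ contains all the invertible elements of $\mathfrak h$.

Let $f_0$ be the characteristic function of a nonempty compact open set of invertible, regular, elliptic elements of $\mathfrak h$, and let $\hat f_0$ be its Fourier transform. For a small scalar $\lambda\neq0$, define a function supported near $-1$ by $f(g_X)=\hat f_0(\lambda^{-1}X)$. We have $-\exp Y=g_X$ with $X=-Y/2+O(Y^3)$. Since $\hat f_0$ is locally constant with compact support, it follows that $f(-\exp Y)=\hat f_0(-Y/(2\lambda))$ when $\lambda$ is small enough. Beuzart-Plessis \cite{BP16} proves that such a function is a cusp form for small $\lambda$: its integral over every coset of the unipotent radical of a proper parabolic subgroup is zero. So $f$ acts by zero on all irreducible representations that are not supercuspidal, and it belongs to the supercuspidal factor of the Hecke algebra.

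By \eqref{eq_weil} and Fourier inversion, $(\omega(f)\phi,\phi')$ is a nonzero constant times
\[\int_{\mathbb W}f_0(-\lambda J(x))\,(\varrho(x)\phi,\phi')\,dx.\]
The first factor is locally constant and not identically zero, so $\omega(f)\neq0$. Thus the supercuspidal direct summand of $\omega|_{H_y}$ is nonzero. It is semisimple because $H_y$ has compact centre, so it has an irreducible quotient.
\end{proof}

\begin{proof}[Proof of Proposition \ref{count}]
\emph{The local conditions.} By Theorem \ref{local_theta}(3), we can choose $W$ and a discrete series representation $\sigma_\infty^0$ with trivial infinitesimal character which lifts to $\pi_\infty^a$. Since $F^+\neq\bQ$, the space $W$ is definite at some real place. Fix lattices in $V$ and $W$. Let $\Sigma$ be a nonempty finite set of nonsplit finite places, such that Theorem \ref{local_theta}(2) applies at all other nonsplit finite places. For $y\in\Sigma$, fix $\sigma_y^0$ as in Lemma \ref{supercuspidal}.

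Choose a split place $t\nmid p$ at which no root of unity of $F$ other than $1$ is congruent to $1$. Let $L_t$ be the principal congruence subgroup of level $t$. Let $v\neq t$ be any $E$-split place, prime to $p$, at which $\mu$ is unramified. Let $\mathcal A$ be the set of automorphic representations $\sigma$ of $H$ such that:
\begin{itemize}
\item $\sigma_\infty=\sigma_\infty^0$, and $\sigma_y=\sigma_y^0$ for $y\in\Sigma$;
\item $\sigma_w$ is an unramified twist of $\St$, and $\sigma_t^{L_t}\neq0$;
\item $\sigma_v$ has unramified central character, and $\sigma$ is unramified at the remaining places.
\end{itemize}
We will show that, for some $c>0$ and all large $k$,
\begin{equation}\label{eq_count}
\sum_{\sigma\in\mathcal A}\mult(\sigma)\dim\sigma_v^{L_{v,k}}\geqslant cN^{k(m^2-1)}.
\end{equation}

\emph{The geometric side.} Let $f\in C_c^\infty(H(\bA^v))$ be supported on elements whose determinant is a unit at all finite places and whose component at $t$ lies in $L_t$. Only finitely many conjugacy classes of $H(F^+)$ have an adelic conjugate in the support of $f\otimes e_{L_{v,1}}$, and they are semisimple. Suppose that one of them is conjugate into $L_{v,k}$ for all $k$. Its characteristic polynomial then has a single root, so it is central. The conditions on the support make it a root of unity, and then make it equal to $1$. Give $H(F^+)\backslash H(\bA)$ volume $1$. For large $k$, the trace formula becomes
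\begin{equation}\label{eq_trace}
\sum_\sigma\mult(\sigma)\operatorname{tr}\sigma(f\otimes e_{L_{v,k}})=f(1)\,e_{L_{v,k}}(1).
\end{equation}
The number $e_{L_{v,k}}(1)$ is a positive constant times $N^{k(m^2-1)}$.

\emph{The test function.} We take $f=\bigotimes f_y$ as follows. At infinity we take a pseudo-coefficient of $\sigma_\infty^0$ \cite{CD90}. At $y\in\Sigma$ we take a matrix coefficient with trace $1$ on $\sigma_y^0$ and trace $0$ on all other irreducible representations. At $w$ we take the Euler--Poincar\'e function
\[f_w=(-1)^{m-1}\sum_\delta(-1)^{\dim\delta}e_{P_\delta},\]
where $\delta$ runs over the faces of an alcove and $P_\delta\subset\GL_m(F_w)$ is the corresponding parahoric subgroup. Its trace is $1$ on the unramified twists of $\St$, and $0$ on all other irreducible unitary representations of infinite dimension \cite[Theorem 2]{Kot88}. At $t$ we take $e_{L_t}$, and elsewhere the unit of the spherical Hecke algebra. The Plancherel formula gives $f(1)>0$.

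Only finitely many unitary representations $\sigma_\infty'\neq\sigma_\infty^0$ have nonzero trace on $f_\infty$, and none of them is square-integrable. The argument of DeGeorge and Wallach \cite{DW78} shows that they contribute $o(N^{k(m^2-1)})$. Indeed, let $L^v$ be a small compact open subgroup under which the finite part of $f$ is bi-invariant. The contribution of $\sigma_\infty'$ is bounded by a constant times
\[d_k=\sum_{\sigma_\infty=\sigma_\infty'}\mult(\sigma)\dim\sigma_f^{L^vL_{v,k}}.\]
The coefficients of $\sigma_\infty'$ are not in $L^2$. So for every $\varepsilon>0$ there is a test function $h$ at infinity with $\|h\|_2\leqslant\varepsilon$ such that $\sigma_\infty'(h)$ has operator norm at least $1$. Apply \eqref{eq_trace} to $(h^**h)\otimes e_{L^v}$. All terms are nonnegative, so $d_k\leqslant\varepsilon^2e_{L^v}(1)e_{L_{v,k}}(1)$ for large $k$.

Now let $\sigma$ have nonzero trace and $\sigma_\infty=\sigma_\infty^0$. If $\sigma_w$ were a character, then $\sigma$ would be a character by strong approximation, which is excluded by its components in $\Sigma$. Hence $\sigma\in\mathcal A$, and its trace is $\dim\sigma_t^{L_t}\cdot\dim\sigma_v^{L_{v,k}}$. The first factor is bounded independently of $\sigma$ \cite{Ber74}. This proves \eqref{eq_count}.

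\emph{The lifts.} All local lifts of a representation $\sigma\in\mathcal A$ are nonzero. Let $\cP=\{\theta(\sigma):\sigma\in\mathcal A\}$. The map $\sigma\mapsto\theta(\sigma)$ is injective, and it does not decrease multiplicities by Proposition \ref{global_theta}. The components of the lifts in $\Sigma$ are fixed, and the other finite components are described by Theorem \ref{local_theta}. This gives (2).

By the same theorem, $\sigma_v$ and $\pi_v=\theta(\sigma_v)$ have the same central character. So the central characters of all the $\sigma$ and $\pi$ are trivial at infinity and on a fixed open subgroup of $T(\bA_f)$. They therefore lie in a fixed finite group. The central character of $\sigma_w$ is $\xi^m$, and (1) follows.

Finally, $\pi_v$ is induced from the parabolic subgroup of type $(m,1)$, and $\mu_v$ is unramified. The Iwasawa decomposition gives
\[\dim\pi_v^{K_{v,k}}=\#\mathbb P^m(\cO_v/v^k)\cdot\dim\sigma_v^{L_{v,k}}\geqslant N^{km}\dim\sigma_v^{L_{v,k}}.\]
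Since $m^2-1+m=n^2-n-1$, statement (3) follows from \eqref{eq_count}.
\end{proof}

\section{Eigenvalues of weight one}\label{sec_galois}

The parameter of a theta lift is the sum of a piece of dimension $m$ and a character. We need the first piece to appear in the cohomology. We arrange this by a suitable choice of Hodge type. Let $\tilde F$ be the Galois closure of $F$, and put $d=[\tilde F:F]$.

\begin{proposition}\label{eigenvalue}
Let $\mu$ be a character of type $\Phi$. There is $a\in\{0,m\}$ with the following property. Let $\sigma$ be as in Theorem \ref{galois}, and suppose that $\pi=\theta(\sigma)$ is automorphic with $\pi_\infty=\pi_\infty^a$. Then $\varphi$ has at least $\mult(\pi)$ eigenvalues $x$ on $M(\pi_f)$, counted with multiplicity, such that
\[x^d=\big(\beta(\mu)\,\xi(\varpi)\big)^d.\]
\end{proposition}
\begin{proof}
The Hecke characters $\mu^{-1}|\cdot|^{-1/2}$ and $\mu|\cdot|^{-1/2}$ are algebraic. Let $\kappa$ and $\kappa'$ be the associated $\ell$-adic characters. Their Hodge--Tate weights at $\tau_0$ are $\epsilon$ and $1-\epsilon$ for some $\epsilon\in\{0,1\}$, and $\kappa(\varphi)=\beta(\mu)$. We take $a=\epsilon m$, and put
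\[\rho'=\rho_\sigma\otimes\kappa,\qquad\rho=\rho'\oplus\kappa'^{\,m}.\]
The Hodge--Tate weights of $\rho$ at $\tau_0$ are $0,\dots,m$, each occurring once. Those of $\rho'$ are $\epsilon,\dots,\epsilon+m-1$, so $a$ is the smallest or the largest of them. Put $x_0=\beta(\mu)\xi(\varpi)$. By Theorem \ref{galois}, the eigenvalues of $\rho'(\varphi)$ are
\[x_0,\ px_0,\ \dots,\ p^{m-1}x_0.\]
The remaining eigenvalue of $\rho(\varphi)$ has absolute value $p^{m/2}$. So $x_0$ is the only one of absolute value $p^{1/2}$.

Let $M$ be the semisimplification of $M(\pi_f)$. By Theorem \ref{local_theta}(1), the polynomial in Theorem \ref{cohomology}(2) is the characteristic polynomial of Frobenius on $\rho$. Chebotarev's theorem gives:
\begin{equation}\label{eq_CH}
\text{for all $\gamma\in\Gal(\overline F/\tilde F)$, the characteristic polynomial of $\rho(\gamma)$ annihilates $\gamma$ on $M$.}
\end{equation}

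Let $\Gamma$ be the identity component of the Zariski closure of the image of $\rho\oplus M$. It is a connected reductive group; let $D$ be a maximal torus of it. The identity \eqref{eq_CH} holds on $\Gamma$. If $\chi$ is a weight of $D$ on $M$, then $D$ is covered by the finitely many closed subsets on which $\chi$ agrees with a weight of $\rho$. As $D$ is irreducible, $\chi$ is a weight of $\rho$.

The Hodge--Tate cocharacter at $\tau_0$ takes values in $\Gamma$ after extension of scalars \cite{Sen73}, and we may conjugate it into $D$. Exactly one weight $\lambda$ of $\rho$ has the value $a$ on it. By the previous paragraph and Theorem \ref{cohomology}(1), $\lambda$ occurs in $M$ at least $\mult(\pi)$ times. By the choice of $a$, it is a vertex of the convex hull of the weights of $\rho'$.

Since $\Pi_w$ is a twist of $\St$, the monodromy operator of $\rho'$ at $w$ has a single Jordan block. So $\Gamma$ contains an element acting on $\rho'$ with a single Jordan block, and the semisimple $\Gamma$-module $\rho'$ is irreducible. The vertices of the convex hull of its weights therefore form a single orbit under the Weyl group. Consequently every vertex occurs in $M$ at least $\mult(\pi)$ times.

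Choose $j\geqslant1$ such that the image of $\varphi^j$ lies in $\Gamma$, and conjugate its semisimple part to an element $z\in D$. The linear form $\chi\mapsto\log|\chi(z)|$ takes distinct values on the weights of $\rho'$. Its minimum is thus attained at a vertex, and this vertex takes the value $x_0^j$ at $z$. Hence $\varphi$ has at least $\mult(\pi)$ eigenvalues $x$ of absolute value $p^{1/2}$ on $M$. Finally, $\varphi^d$ fixes $\tilde F$. By \eqref{eq_CH}, each such $x^d$ is an eigenvalue of $\rho(\varphi^d)$, and its absolute value shows that it is $x_0^d$.
\end{proof}

\section{Proof of the main theorem}\label{sec_proof}

Two difficulties remain. The geometric components of $X_K$ need not be defined over $\bF_p$, and the eigenvalues are only correct up to roots of unity. We remove both by twisting $X_K$ by a Hecke operator.

\begin{lemma}\label{roots}
Let $u$ be a split place, and let $\zeta\in\cO_u^\times$ be a root of unity of order $r$ prime to $u$. Let $K_u\subset\GL_n(\cO_u)$ be the group of matrices congruent modulo $u$ to a matrix of the form $\operatorname{diag}(1,\dots,1,*)$. Put $g_u=\operatorname{diag}(\zeta,1,\dots,1,\zeta^{-1})$. Then $g_u$ normalizes $K_u$, and for every unramified principal series $\pi_u$, all $r$-th roots of unity are eigenvalues of $g_u$ on $\pi_u^{K_u}$.
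\end{lemma}
\begin{proof}
The vectors fixed by the principal congruence subgroup are the functions on the flag variety over the residue field. The diagonal torus modulo scalars acts freely on the orbit of a flag whose line is spanned by $(1,\dots,1)$. So every character of the finite torus that is trivial on scalars occurs. In particular, $\operatorname{diag}(x_1,\dots,x_n)\mapsto\chi(x_1/x_2)$ occurs for every character $\chi$ of the multiplicative group of the residue field. The corresponding vectors are fixed by $K_u$, and $g_u$ acts on them by $\chi(\zeta)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Choice of the representations.} Take $F$, $w$ and $\mu_1,\dots,\mu_s$ from Proposition \ref{realization}, and let $a_i$ be given by Proposition \ref{eigenvalue} for $\mu_i$. Apply Proposition \ref{count} to each pair $(\mu_i,a_i)$, with the same group $G$ and the same place $v\nmid pn$. We obtain sets $\cP_1,\dots,\cP_s$. We may use a common integer $r_0$ and a common group $K^{p,v}$, small enough for $K^{p,v}K_{v,1}$ to be neat. Choose a multiple $r$ of $nr_0$ such that
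\begin{equation}\label{eq_roots}
(x/\alpha_i)^r=1
\end{equation}
for all $i$, all $\pi\in\cP_i$ and all eigenvalues $x$ supplied by Proposition \ref{eigenvalue}. This is possible because $\xi(\varpi)^{r_0}=1$ and $\beta(\mu_i)/\alpha_i$ is a root of unity.

Put $K_k=K^{p,v}K_{v,k}K_p$. Since $v\nmid n$, the group $\det K_{v,k}=(\cO_v^\times)^n$ does not depend on $k$. Neither does $\Delta=\Delta_{K_k}$. At all $E$-split places $u$ outside a fixed finite set, $K^{p,v}$ has $\GL_n(\cO_u)$ as a direct factor, and every $\pi\in\bigcup\cP_i$ is unramified and tempered. Such a component $\pi_u$ is an irreducible unramified principal series. The auxiliary places below are distinct places of this kind.

\emph{Auxiliary levels.} By Hilbert's Theorem 90, the map $x\mapsto x/\bar x$ makes $\Delta$ a quotient of a ray class group of $F$. Every ray class contains infinitely many primes of degree one, and almost all of these are $E$-split. So for each $\delta\in\Delta$ we can choose an auxiliary place $u_\delta$ whose uniformizers have class $\delta$. Replace the level at $u_\delta$ by an Iwahori subgroup. This subgroup is normalized by an element $\eta_\delta$ whose determinant is a uniformizer and whose $n$-th power is central.

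Choose one more auxiliary place $u$, over a prime totally split in $F(e^{2\pi i/r})$, and replace the level there by the group $K_u$ of Lemma \ref{roots}. We keep the notation $K_k$ for the new levels. Their determinants have not changed, so $\Delta$ has not changed.

\emph{The curves.} The elements $\eta_\delta$ and $g_u$ define commuting automorphisms of finite order of $X_{K_k}$ over $\bF_p$, compatibly with $k$. By Proposition \ref{connected}, the geometric components of $X_{K_k}$ form a principal homogeneous space under $\Delta$, which is independent of $k$. The $\eta_\delta$ induce all its translations, and $g_u$ acts trivially on it. Since $\Fr$ commutes with the $\eta_\delta$, it also acts by a translation. Hence there is $\delta$ such that, for $g=g_u\eta_\delta$, the map $g\circ\Fr$ preserves each geometric component.

Let $X_k'$ be the twist of $X_{K_k}$ over $\bF_p$ whose Frobenius endomorphism is $g\circ\Fr$. It is a disjoint union of $|\Delta|$ curves over $\bF_p$. The automorphisms $\eta_{\delta'}$ descend to $X_k'$, so these curves are all isomorphic over $\bF_p$. Choose a compatible system of components $D_k\subset X_k'$. The map $D_k\to D_1$ is \'etale of degree at most $N^{(k-1)(n^2-1)}$. The Hurwitz formula gives the required bound on the genus.

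\emph{The multiplicities.} Let $\pi\in\cP_i$. Let $M_1\subset M(\pi_f)$ be the sum of the generalized eigenspaces of $\varphi$ for the eigenvalues in Proposition \ref{eigenvalue}. Then $\dim M_1\geqslant\mult(\pi)$. Write
\[\pi_f^{K_k(w)}\otimes M_1=\pi_u^{K_u}\otimes M_2,\]
where $M_2$ is the tensor product of $M_1$ with the invariants away from $u$. By Proposition \ref{count}(2),
\[\dim M_2\geqslant\mult(\pi)\dim\pi_v^{K_{v,k}}.\]
The element $\eta_\delta^n$ is central and $nr_0$ divides $r$, so $\eta_\delta^r$ acts trivially on $\pi$. By \eqref{eq_roots}, every eigenvalue of $\eta_\delta\varphi$ on $M_2$ is $\alpha_i$ times an $r$-th root of unity. By Lemma \ref{roots}, the inverse of this root of unity is an eigenvalue of $g_u$ on $\pi_u^{K_u}$. Hence $\alpha_i$ is an eigenvalue of $g\varphi$ on $\pi_u^{K_u}\otimes M_2$ with multiplicity at least $\dim M_2$.

Distinct elements of $\cP_i$ have distinct finite parts, so these multiplicities add up in $H^m(S_{K_k(w)})$. By Proposition \ref{count}(3), their sum is at least $cN^{k(n^2-n-1)}$ for large $k$. Proposition \ref{weight_one} transfers this bound to $H^1(X_k')$ at the cost of a factor $n$. It follows that $\alpha_i$ is an eigenvalue of Frobenius on $H^1(D_k)$ with multiplicity at least
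\[\frac{c}{n|\Delta|}\,N^{k(n^2-n-1)}.\qedhere\]
\end{proof}

\end{document}
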